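\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.15in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\SetKwFor{RepTimes}{repeat}{times}{end}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\TV}{d_{TV}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Mix}{\texttt{Mix}}
\newcommand{\Cool}{\texttt{Cool}}
\newcommand{\Heat}{\texttt{Heat}}
\newcommand{\Zin}{\texttt{Zoom\_in}}
\newcommand{\Zout}{\texttt{Zoom\_out}}
\newcommand{\Refe}{\texttt{Reference}}

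\title{Sampling from a Convex Body Exactly in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sampling a random point of a convex body given by a membership oracle is a central problem of randomized algorithms. The known polynomial-time samplers are approximate, and their running time grows without bound as the allowed error tends to zero. This leaves a basic question: can a point be sampled \emph{exactly} uniformly in expected polynomial time?

We show that it can. If $K\subset\R^n$ contains the unit ball and lies in the ball of radius $R$, our algorithm returns an exactly uniform point of $K$ after $O(n^2R^2\log^8(nR))$ membership queries in expectation. For $R=O(\sqrt n)$ this is $\tilde O(n^3)$, the cost of approximate sampling by Gaussian cooling. As T\v{e}tek did to sample an edge of a graph exactly, we obtain a pointwise guarantee from a random walk, then remove the remaining deviation. Here the deviation cannot be computed, so we access it only through coin flips.

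We also show that the dependence on $R$ can be made logarithmic, and that general log-concave densities can be sampled exactly in expected polynomial time.
\end{abstract}

\section{Introduction}
Dyer, Frieze and Kannan \cite{DFK} showed that a nearly uniform point of a convex body can be found with polynomially many membership queries. Their algorithm and its successors are the main tool for volume computation and for integration in high dimension. Later work has reduced the running time and has also strengthened the meaning of ``nearly uniform''. The early guarantees were in total variation distance. Kook and Zhang \cite{KZ} bound the ratio between the output density and the uniform density by $1+\epsilon$ at every point, with polylogarithmic dependence on $1/\epsilon$.

The natural end point of this development is $\epsilon=0$. Rejection sampling from a ball achieves it, but may take exponential time. To the best of our knowledge, no polynomial bound was known for general convex bodies.

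In discrete problems, a pointwise guarantee can often be turned into exactness. T\v{e}tek \cite{Tetek} did this for sampling an edge of a graph. He runs a pointwise accurate sampler almost always. With tiny probability, he instead computes all of its output probabilities and samples from what is missing. G\"obel, Liu, Manurangsi and Pappik \cite{GLMP} gave such a reduction for rapidly mixing chains on finite state spaces. Both arguments need a slow procedure that computes the output distribution exactly. For a convex body no such procedure exists, since finitely many membership queries do not even determine the volume. In this paper we carry out the correction without computing the distribution, and obtain an exact sampler whose expected number of queries is $\tilde O(n^2R^2)$.

\section{Preliminaries}\label{sec:prelim}
Let $\B$ be the Euclidean unit ball of $\R^n$. We are given $R\ge2$ and a membership oracle for a convex set $K$ with $\B\subseteq K\subseteq R\B$. As is usual for this problem, we compute with real numbers. Arithmetic, comparisons, rounding, $\exp$, $\ln$, square roots, and drawing a uniform or Gaussian number have unit cost.

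\begin{definition}
A procedure that may fail has \emph{output density} $f$ with respect to $\pi$ if, for every measurable $S$, it returns a point of $S$ with probability $\int_Sf\,d\pi$. It is \emph{pointwise $\epsilon$-close} to $\pi$ on $K$ if $|f-1|\le\epsilon$ on $K$.
\end{definition}

\begin{definition}
A \emph{$p$-coin} is a procedure that returns heads with probability exactly $p$, independently in each call. The value $p$ need not be known.
\end{definition}

\paragraph{Softening the body.}
Let $\|x\|_K=\inf\{s>0:x/s\in K\}$. This function is convex and $1$-Lipschitz, and $\|x\|_K\ge|x|/R$. Put
\[
G=2n,\qquad V(x)=G\max\{\|x\|_K-1,0\}.
\]
Then $V$ is convex, $G$-Lipschitz and zero on $K$, and $V(x)\ge G(|x|/R-1)$. For $t>0$ and $c\in\R^n$ define the probability measures
\[
\mu_{t,c}(dx)\propto\exp\big(-V(x)-t|x|^2/2+\ip cx\big)\,dx,\qquad t_0=R^{-2},\qquad\pi=\mu_{t_0,0}.
\]
We have $\int e^{-V}=\vol(K)\int_0^\infty e^{-s}(1+\frac s{2n})^n\,ds\le2\vol(K)$, and $e^{-t_0|x|^2/2}\ge e^{-1/2}$ on $K$. Hence
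\begin{equation}\label{eq:mass}
\pi(K)\ge0.3 .
\end{equation}
Our algorithms access $V$ only through \emph{tests}. A test with arguments $x,x'\in\R^n$ and $\kappa\in\R$ succeeds with probability $\min\{1,e^{V(x)-V(x')-\kappa}\}$. Lemma~\ref{lem:cost} implements tests exactly by membership queries.

\paragraph{Strong log-concavity.}
Let $\mu\propto e^{-U}$, where $U-t|x|^2/2$ is convex. Examples are $\mu_{t,c}$ and Gaussians with covariance $I/t$. Such a measure satisfies the logarithmic Sobolev inequality $\mathrm{KL}(\nu\|\mu)\le\frac1{2t}\E_\nu|\nabla\ln\frac{d\nu}{d\mu}|^2$, and no smoothness of $U$ is needed \cite{BL}. We use three standard consequences \cite{Ledoux}.
\begin{itemize}
\item[(P1)] $\Var_\mu f\le\E_\mu|\nabla f|^2/t$ for locally Lipschitz $f\in L^2(\mu)$.
\item[(P2)] If $f$ is $L$-Lipschitz, then $\E_\mu e^{s(f-\E f)}\le e^{s^2L^2/(2t)}$ for all real $s$. Integrating over a Gaussian $s$ gives $\E_\mu e^{t(f-\E f)^2/(4L^2)}\le\sqrt2$.
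\item[(P3)] If $\ln\frac{d\nu}{d\mu}$ is $L$-Lipschitz, then $|\E_\nu x-\E_\mu x|\le L/t$.
\end{itemize}
For (P3), take a unit vector $u$. The variational formula for entropy and (P2) give $L\ip u{\E_\nu x-\E_\mu x}\le\mathrm{KL}(\nu\|\mu)+L^2/(2t)\le L^2/t$.

\paragraph{Parameters.}
Let $\Lambda=\lceil C_0\ln(nR)\rceil$, where $C_0$ is a sufficiently large absolute constant. A quantity is \emph{negligible} if it is at most $(nR\Lambda)^{O(1)}e^{-\Omega(\Lambda)}$, with implied constants that do not depend on $C_0$. Square roots and sums of polynomially many such quantities are negligible. By the choice of $C_0$, each negligible quantity below is smaller than any constant we compare it with. Set
\[
h=\frac1{G^2\Lambda},\qquad N(t)=1+\Big\lceil\Lambda\Big(1+\frac1{ht}\Big)\Big\rceil,\qquad r(t)=\min\{R,\sqrt{n/t}\}.
\]
Note that $(1+ht)^{1-N(t)}\le e^{-\Lambda}$, and that $t\,r(t)^2\ge1$ for $t\ge t_0$. Define
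\[
\delta_i=\frac1{\Lambda^3r(t_{i-1})^2},\qquad t_i=t_{i-1}+\delta_i,
\]
and let $\ell$ be the first index with $t_\ell\ge nG^2$. Since $\delta_i\le t_{i-1}$,
\begin{equation}\label{eq:schedule}
\sum_{i=1}^\ell\frac{\delta_i}{t_{i-1}}\le2\ln\frac{t_\ell}{t_0}=O(\log(nR)).
\end{equation}
Substituting $1=\Lambda^3\delta_ir(t_{i-1})^2$ and using $r(t)^2\le n/t$ and $r(t)\le R$, respectively, we get
\begin{equation}\label{eq:levels}
\ell=O(n\Lambda^4),\qquad\sum_{i=0}^{\ell-1}\frac1{t_i}=O(R^2\Lambda^4).
\end{equation}

\section{Our results}
In Section~\ref{sec:approx}, we construct an approximate sampler with two properties. Its output density is bounded from below at \emph{every} point of $K$. Moreover, up to a constant factor, the density at any given point is the bias of a coin that we can flip with $\tilde O(n^2R^2)$ queries. Getting both properties at this cost is the main technical step.

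In Section~\ref{sec:exact}, we use these properties to sample from the \emph{exact uniform distribution} on $K$ with $O(n^2R^2\log^8(nR))$ queries in expectation (Theorem~\ref{thm:main}). In Section~\ref{sec:general}, we deduce exact samplers with expected running time $\mathrm{poly}(n,\log R)$ for convex bodies and for log-concave densities (Theorems~\ref{thm:round} and~\ref{thm:logconcave}).

\subsection{Techniques}
The edge sampler of \cite{Tetek}, which uses a walk from \cite{ERR}, has three parts. Rejection sampling with a threshold $\theta$ handles the light vertices. A random walk carries probability from them to the heavy vertices, where the threshold is too small. Finally, the output probabilities are expressed by a backward recursion along the walk, and their deviation from uniform is corrected. Each part has a loose analogue in our sampler.

\emph{Light points.} We anneal from a narrow distribution to $\pi$, record the importance weight $W$ of the run, and keep the end point with probability $\min\{1,W/\theta\}$. This undersamples the points that are reached by runs with $W>\theta$. These points are our heavy points. They have small measure, but the density on them may be arbitrarily small.

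\emph{Reaching heavy points.} We next apply a walk that preserves $\pi$. The resulting density at $y$ is an average over the \emph{reversed} walk started at $y$. So the reversed walk has to mix from every starting point, including a sharp corner. We get this from a walk that zooms in on its end point by stochastic localization. Its reversal zooms out through distributions of which each is a warm start for the next, wherever $y$ lies.

\emph{Correction.} Running both stages backwards from $y$ gives an $a(y)$-coin, where $a(y)$ is proportional to the output density. We want to keep $y$ with probability proportional to $1/a(y)$, which needs a lower bound on $a$ that holds with certainty. Our bound depends on a partition function that we can only estimate, and the estimate is occasionally wrong. We therefore build a second coin whose bias $b$ has the order of this lower bound, whether or not the estimate is right. We then keep $y$ with probability $b/(5a(y))$. As in \cite{Tetek}, the correction is sometimes very expensive, but too rarely to affect the expected cost.

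\section{Related results}
For approximate sampling, Lov\'asz and Vempala \cite{LV} showed that hit-and-run mixes from any interior point. Cousins and Vempala \cite{CV} introduced Gaussian cooling, which uses $\tilde O(n^3)$ queries for well-rounded bodies. Kook and Zhang \cite{KZ}, building on \cite{KVZ}, obtained the same bound with a one-sided pointwise guarantee. Mangoubi and Vishnoi \cite{MV} gave pointwise guarantees for log-concave densities on polytopes. Kook and Vempala \cite{KV25,KV26} have since obtained subcubic approximate samplers for near-isotropic inputs. We do not match these subcubic bounds. Also, our bound is in terms of the outer radius, which can be larger than the second-moment radius used in that line of work. For smooth strongly log-concave densities, exact simulation of diffusions has been used to speed up high-accuracy sampling \cite{CCRZ}.

The classical exact methods are coupling from the past \cite{PW} and Fill's algorithm \cite{Fill}. The latter also decides on acceptance by running a chain backwards. Both need a way to detect coalescence from all starting states. Closest to our correction step is the work of Lee, Doucet and \L atuszy\'nski \cite{LDL}. They use Bernoulli factories \cite{KO,NP} to sample exactly, given a known lower bound on the probability of moving to an atom.

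Several of our ingredients are known. The weight identity in Lemma~\ref{lem:reverse}(a) is that of annealed importance sampling \cite{Jarzynski,Neal}, and our schedule is modelled on \cite{CV}. Stochastic localization is due to Eldan \cite{Eldan}. Our basic step is a version of the proximal sampler \cite{LST,CCSW}. Dimension-free approximate implementations of that sampler for Lipschitz potentials appear in \cite{GLL,FYC}. Lemma~\ref{lem:divide} combines the two-coin method \cite{GLR} with Huber's linear factories \cite{Huber16,Huber17}. We include proofs of the versions we need.

\section{Approximate sampling}\label{sec:approx}
The basic step is Algorithm~\ref{alg:mix}. We write $M_{t,c}$ for its transition kernel.

\begin{algorithm}[ht]
\RepTimes{$N(t)$}{
Draw $z\sim\cN(x,hI)$ and let $\gamma=\cN\big(\frac{c+z/h}{t+1/h},\frac{I}{t+1/h}\big)$\;
\RepTimes{$\Lambda$}{
Draw $x'\sim\gamma$, and set $x\leftarrow x'$ with probability $\min\{1,e^{V(x)-V(x')}\}$\;
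}
}
Return $x$\;
\caption{$\Mix(t,c,x)$}\label{alg:mix}
\end{algorithm}

From it we build four walks. In each of them $c_0=0$. The draws from $\mu_{t_\ell,c}$ are exact (Observation~\ref{obs:top}). The \emph{weight} of a sequence $x_0,\dots,x_\ell$ is
\[
W=\exp\Big(\sum_{i=1}^\ell\delta_i|x_i|^2/2\Big).
\]
\begin{itemize}
\item $\Cool$: Draw $x_\ell\sim\mu_{t_\ell,0}$. For $i=\ell-1,\dots,0$, set $x_i=\Mix(t_i,0,x_{i+1})$. Return $x_0$ and $W$.
\item $\Heat(x_0)$: For $i=0,\dots,\ell-1$, set $x_{i+1}=\Mix(t_i,0,x_i)$. Return $W$.
\item $\Zin(x_0)$: For $i=0,\dots,\ell-1$, set $x_{i+1}=\Mix(t_i,c_i,x_i)$ and draw $c_{i+1}\sim\cN(c_i+\delta_{i+1}x_{i+1},\delta_{i+1}I)$. Return $y\sim\mu_{t_\ell,c_\ell}$.
\item $\Zout(y)$: For $i=0,\dots,\ell-1$, draw $c_{i+1}\sim\cN(c_i+\delta_{i+1}y,\delta_{i+1}I)$. Draw $x_\ell\sim\mu_{t_\ell,c_\ell}$. For $i=\ell-1,\dots,0$, set $x_i=\Mix(t_i,c_i,x_{i+1})$. Return $x_0$.
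\end{itemize}
The approximate sampler is Algorithm~\ref{alg:attempt}.

\begin{algorithm}[ht]
$(x,W)\leftarrow\Cool$\;
With probability $1-\min\{1,W/\theta\}$, fail\;
Return $\Zin(x)$\;
\caption{\texttt{Sampling\_attempt}$(\theta)$}\label{alg:attempt}
\end{algorithm}

We first treat the top level, then $\Mix$, and then the four walks.

\begin{observation}\label{obs:top}
If $t\ge nG^2$, then $\mu_{t,c}$ can be sampled exactly by rejection. Each trial uses one test and succeeds with probability at least $e^{-3}$.
\end{observation}
\begin{proof}
Let $\bar x=c/t$. Propose $x=\bar x+u$, where $u$ is a centred Gaussian with covariance $I/(t(1-\frac1{2n}))$. Put $D=t|u|^2/(4n)$. The ratio of $\mu_{t,c}$ to the proposal is proportional to $p=\exp(V(\bar x)-V(x)-D-1)$. Since $|V(\bar x)-V(x)|\le G|u|\le D+nG^2/t\le D+1$, we have $e^{-2D-2}\le p\le1$. Accept with probability $p$. As $\E D\le1/2$, Jensen's inequality gives $\E p\ge e^{-3}$.
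\end{proof}

In Algorithm~\ref{alg:mix}, let $\rho_z\propto e^{-V}\gamma$. Then $\rho_z=\mu_{t+1/h,\,c+z/h}$, which is the conditional law of $x$ given $z$ when $x\sim\mu_{t,c}$. The \emph{ideal step} $P$ draws $z\sim\cN(x,hI)$ and then draws the new point from $\rho_z$. It is reversible with respect to $\mu_{t,c}$.

\begin{lemma}\label{lem:ideal}
Let $t\ge t_0$ and $\mu=\mu_{t,c}$.
\begin{itemize}
\item[(a)] If $\ln f$ is $L$-Lipschitz, then $\ln Pf$ is $L/(1+ht)$-Lipschitz.
\item[(b)] $\E_{x\sim\mu}\TV(P^{N(t)}(x,\cdot),\mu)$ is negligible.
\end{itemize}
\end{lemma}
\begin{proof}
Let $F(z)=\int f\,d\rho_z$, so that $Pf(x)=\E F(x+\sqrt h\,\xi)$ for a standard Gaussian $\xi$. The vector $h\nabla\ln F(z)$ is the mean of $f\rho_z/F(z)$ minus the mean of $\rho_z$. By (P3), $|\nabla\ln F|\le L/(h(t+1/h))=L/(1+ht)$. Averaging translates of $F$ preserves this bound, which proves (a).

For (b), let $f$ take values in $[1,2]$. Then so does $F$, and $\nabla Pf(x)=h^{-1/2}\E[(F(x+\sqrt h\,\xi)-\frac32)\xi]$ has norm at most $h^{-1/2}$. Thus $\ln Pf$ is $h^{-1/2}$-Lipschitz. By (a), $P^{N(t)}f$ is $2h^{-1/2}e^{-\Lambda}$-Lipschitz. Its mean under $\mu$ is that of $f$, so
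\[
\TV(P^{N(t)}(x,\cdot),\mu)\le2h^{-1/2}e^{-\Lambda}\,\E_{x'\sim\mu}|x-x'|.
\]
For independent $x,x'\sim\mu$, (P1) gives $\E|x-x'|\le\sqrt{2n/t}\le R\sqrt{2n}$.
\end{proof}

To compare $\Mix$ with the ideal step, fix $z$ and put
\[
w=\exp(\E_\gamma V-V),\qquad A=\{x:|\ln w(x)|\le1/4\},\qquad\text{so that }\rho_z=w\gamma/\E_\gamma w .
\]
The covariance of $\gamma$ is at most $hI$, and $G^2h=1/\Lambda$. By Jensen's inequality, (P2) and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:gauss}
\E_\gamma w\ge1,\qquad\E_\gamma w^{\pm2}\le2,\qquad\gamma(A^c)\le2e^{-\Lambda/32},\qquad\rho_z(A^c)\le\sqrt{2\gamma(A^c)} .
\end{equation}
These bounds hold for all $z$ and $c$.

\begin{lemma}\label{lem:mix}
Let $t\ge t_0$ and $\mu=\mu_{t,c}$. The kernel $M_{t,c}$ is reversible with respect to $\mu$. The quantity $\E_{x\sim\mu}\TV(M_{t,c}(x,\cdot),\mu)$ is at most a negligible $\eta$ that does not depend on $t$ or $c$.
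\end{lemma}
\begin{proof}
One iteration of the inner loop is a Metropolis step $Q_z$, which is reversible for $\rho_z$. Since $\rho_z$ is the law of $x$ given $z$, one iteration of the outer loop is reversible for $\mu$. So is its power $M_{t,c}$.

For $x,x'\in A$, the acceptance probability is at least $e^{-1/2}$, and $\gamma\ge e^{-1/4}\rho_z$ on $A$. Hence $Q_z(x,\cdot)\ge e^{-3/4}\rho_z|_A$ for all $x\in A$, and this measure has mass at least $0.4$. Start two copies of $Q_z$ at independent samples from $\rho_z$. Couple them so that they meet with probability at least $0.4$ whenever both are in $A$, and stay together afterwards. Each copy is stationary, so
\[
\E_{x\sim\rho_z}\TV(Q_z^\Lambda(x,\cdot),\rho_z)\le2\Lambda\rho_z(A^c)+0.6^\Lambda,
\]
which is negligible. Thus, from $x\sim\mu$, an outer iteration can be coupled with an ideal step so that they differ with negligible probability. The ideal chain is stationary, so a union bound couples all $N(t)$ steps. Lemma~\ref{lem:ideal}(b) finishes the proof.
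\end{proof}

Lemma~\ref{lem:mix} concerns only typical starting points. To apply it along a walk, we need consecutive distributions to overlap. This follows from a bound on their width.

\begin{lemma}\label{lem:radius}
Let $t\ge t_0$, $y\in K$ and $|c-ty|\le2\sqrt{\Lambda nt}$. For $x\sim\mu_{t,c}$ and $r=r(t)$,
\[
\E|x-y|\le6\Lambda r,\qquad\E|x-y|^2\le37\Lambda^2r^2,\qquad\E\exp\Big(\frac{3|x-y|^2}{\Lambda^3r^2}\Big)\le4 .
\]
\end{lemma}
\begin{proof}
Write $\mu_{t,c}\propto e^{-U}$ with $U(x)=V(x)+t|x-y|^2/2-\ip{c-ty}x$, and let $s=\E|x-y|$. Integration by parts gives $\E\ip{x-y}{\nabla U(x)}=n$. By convexity, $\ip{x-y}{\nabla V(x)}\ge V(x)-V(y)=V(x)$. Therefore
\[
\E V+ts^2\le n+2s\sqrt{\Lambda nt}.
\]
Dropping $\E V$ gives $s\le3\sqrt{\Lambda n/t}$. Substituting this back gives $\E V\le7\Lambda n$. Since $V(x)\ge2n(|x|/R-1)$, we get $s\le\E|x|+R\le6\Lambda R$. This proves the first bound.

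The second follows from (P1) and $1/t\le r^2$. For the third, use $|x-y|^2\le2s^2+2(|x-y|-s)^2$. By (P2), the expectation is at most $e^{216/\Lambda}\sqrt2\le4$.
\end{proof}

\begin{lemma}\label{lem:descend}
In $\Cool$, the law of $(x_0,\dots,x_\ell)$ is within negligible total variation distance of $\bigotimes_i\mu_{t_i,0}$. For every $y\in K$, the law of $\Zout(y)$ is within negligible total variation distance of $\pi$.
\end{lemma}
\begin{proof}
In both walks $c_i=c_{i-1}+\delta_iy+\xi_i$. In $\Zout$, the $\xi_i\sim\cN(0,\delta_iI)$ are independent. In $\Cool$, $y=0$ and $\xi_i=0$. Given the $c_i$, write $\mu_i=\mu_{t_i,c_i}$ and
\[
\varepsilon_i(x)=\TV(M_{t_i,c_i}(x,\cdot),\mu_i),\qquad e_i=\E_{x\sim\mu_i}\varepsilon_{i-1}(x).
\]
Coupling the points one at a time shows that $(x_\ell,\dots,x_0)$ is within distance $\sum_{i\ge1}e_i$ of independent samples from $\mu_\ell,\dots,\mu_0$. Since $\mu_0=\pi$, it suffices to show that each $\E e_i$ is negligible.

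The vector $c_{i-1}-t_{i-1}y$ is $-t_0y$ plus a centred Gaussian with covariance at most $t_{i-1}I$. Also $|t_0y|\le\sqrt{t_0}$. So, except with negligible probability, $(t_{i-1},c_{i-1})$ satisfies the hypothesis of Lemma~\ref{lem:radius}. In the exceptional case we use $e_i\le1$. Otherwise, fix $c_{i-1}$. We have $\mu_i\propto e^g\mu_{i-1}$, where
\[
g(x)=\ip{\xi_i}{x-y}-\delta_i|x-y|^2/2 .
\]
Let $\E_x$ denote expectation over $x\sim\mu_{i-1}$. By the Cauchy--Schwarz inequality, Jensen's inequality and Lemma~\ref{lem:mix},
\[
e_i=\frac{\E_x[e^g\varepsilon_{i-1}]}{\E_xe^g}\le\sqrt\eta\,\big(\E_xe^{2g}\big)^{1/2}\big(\E_xe^{-2g}\big)^{1/2}.
\]
For each $x$ we have $\E_{\xi_i}e^{\pm2g(x)}\le e^{3\delta_i|x-y|^2}$. Averaging over $\xi_i$ and using Cauchy--Schwarz once more,
\[
\E_{\xi_i}e_i\le\sqrt\eta\;\E_xe^{3\delta_i|x-y|^2}\le4\sqrt\eta,
\]
by Lemma~\ref{lem:radius} and the definition of $\delta_i$.
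\end{proof}

Let $\psi(t)=\ln\int e^{-V(x)-t|x|^2/2}\,dx$ and $Z=e^{\psi(t_0)-\psi(t_\ell)}$. The algorithm does not know $Z$, but one run of $\Cool$ estimates it.

\begin{lemma}\label{lem:weight}
The weight returned by $\Cool$ satisfies $|W/Z-1|\le0.01$ with probability at least $0.995$.
\end{lemma}
\begin{proof}
With moments taken under $\mu_{t,0}$, we have $\psi'(t)=-\frac12\E|x|^2$ and $\psi''(t)=\frac14\Var|x|^2$. By (P1) and Lemma~\ref{lem:radius}, $\psi''(t)\le37\Lambda^2r(t)^2/t$. So by \eqref{eq:schedule},
\[
S:=\sum_{i=1}^\ell\delta_i^2\max_{[t_{i-1},t_i]}\psi''\le\frac{37}\Lambda\sum_{i=1}^\ell\frac{\delta_i}{t_{i-1}}=O(1/C_0).
\]
Suppose that the $x_i\sim\mu_{t_i,0}$ are independent. Then $\ln W$ has variance at most $S$. Its mean is $-\sum_i\delta_i\psi'(t_i)$, which is within $S/2$ of $\ln Z$ by Taylor's theorem. The claim follows from Chebyshev's inequality and Lemma~\ref{lem:descend}, for large enough $C_0$.
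\end{proof}

The previous three lemmas are estimates. Exactness will come from the following two identities, which have no error terms.

\begin{lemma}\label{lem:reverse}
\begin{itemize}
\item[(a)] Let $\mathcal Q$ be the law of $(x_0,\dots,x_\ell)$ in $\Cool$. Let $\mathcal P$ be its law in $\Heat(x_0)$ with $x_0\sim\pi$. Then $d\mathcal P=(W/Z)\,d\mathcal Q$.
\item[(b)] The pair $(x,\Zin(x))$ with $x\sim\pi$ has the same law as the pair $(\Zout(y),y)$ with $y\sim\pi$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $\mu_i=\mu_{t_i,c_i}$ and $M_i=M_{t_i,c_i}$. By reversibility,
\begin{equation}\label{eq:db}
\mu_i(dx_i)M_i(x_i,dx_{i+1})=\mu_i(dx_{i+1})M_i(x_{i+1},dx_i).
\end{equation}
In (a), all $c_i$ are zero, and $\mu_i(dx)=e^{\delta_{i+1}|x|^2/2+\psi(t_{i+1})-\psi(t_i)}\mu_{i+1}(dx)$. Start from $\mathcal P=\mu_0(dx_0)\prod_iM_i(x_i,dx_{i+1})$. Apply \eqref{eq:db} and this identity alternately, for $i=0,\dots,\ell-1$. The result is $(W/Z)\,\mu_\ell(dx_\ell)\prod_iM_i(x_{i+1},dx_i)=(W/Z)\mathcal Q$.

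For (b), let $k_i(x)$ be the density of $\cN(c_i+\delta_{i+1}x,\delta_{i+1}I)$ at $c_{i+1}$. As a function of $x$, it is proportional to $\exp(\ip{c_{i+1}-c_i}x-\delta_{i+1}|x|^2/2)$. Hence, with $\bar k_i=\int k_i\,d\mu_i$,
\begin{equation}\label{eq:bayes}
k_i(x)\mu_i(dx)=\bar k_i\,\mu_{i+1}(dx).
\end{equation}
Omitting the factor $dc_1\cdots dc_\ell$, the joint law of all variables in $\Zin$ is
\begin{align*}
\pi(dx_0)\prod_i\big[M_i(x_i,dx_{i+1})k_i(x_{i+1})\big]\,\mu_\ell(dy)
&=\Big(\prod_i\bar k_i\Big)\mu_\ell(dy)\;\mu_\ell(dx_\ell)\prod_iM_i(x_{i+1},dx_i)\\
&=\pi(dy)\Big(\prod_ik_i(y)\Big)\mu_\ell(dx_\ell)\prod_iM_i(x_{i+1},dx_i).
\end{align*}
The first equality applies \eqref{eq:db} and \eqref{eq:bayes} alternately. The second applies \eqref{eq:bayes} at the point $y$. The last expression is the joint law in $\Zout$.
\end{proof}

For $\theta>0$, define
\[
\lambda=\min\{1,\theta/Z\},\qquad\varphi(x)=\E\min\{1,\theta/\Heat(x)\},\qquad a(y)=\E\,\varphi(\Zout(y)).
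\]
One run of $\Heat$ gives a $\varphi(x)$-coin. One run of $\Zout$ followed by $\Heat$ gives an $a(y)$-coin. Let $p(x)=\Pr[\Heat(x)\le1.01Z]$. Then
\begin{equation}\label{eq:phi}
\int\varphi\,d\pi\le\lambda,\qquad\varphi\ge\frac\lambda{1.01}\,p,\qquad\int p\,d\pi\ge0.98 .
\end{equation}
The first bound holds because $\varphi\le1$ and $\E_{\mathcal P}[1/W]=1/Z$. The second is immediate. For the third, Lemmas~\ref{lem:weight} and~\ref{lem:reverse}(a) give $\mathcal P(|W/Z-1|\le0.01)\ge0.99\cdot0.995$.

We can now describe the output of the approximate sampler.

\begin{theorem}\label{thm:approx}
For every $\theta>0$, Algorithm~\ref{alg:attempt} has output density $(Z/\theta)\,a(y)$ with respect to $\pi$, and $a(y)\ge0.96\lambda$ for every $y\in K$. In particular, if $|\theta/Z-1|\le0.01$, the algorithm is pointwise $0.05$-close to $\pi$ on $K$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:reverse}(a), the runs of $\Cool$ that survive line 2 have measure
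\[
\min\{1,W/\theta\}\,d\mathcal Q=\frac Z\theta\min\{1,\theta/W\}\,d\mathcal P .
\]
So the point $x$ passed to line 3 has density $(Z/\theta)\varphi(x)$ with respect to $\pi$. By Lemma~\ref{lem:reverse}(b), the output has density $(Z/\theta)a(y)$. For $y\in K$, Lemma~\ref{lem:descend} and \eqref{eq:phi} give
\[
a(y)\ge\frac\lambda{1.01}\,\E\,p(\Zout(y))\ge\frac\lambda{1.01}(0.98-0.01)\ge0.96\lambda .
\]
The last claim follows since also $a\le1$.
\end{proof}

\section{Exact sampling}\label{sec:exact}
It remains to cancel the factor $a(y)$. If $\theta\ge Z/2$ were certain, we could keep $y$ with probability $1/(10a(y))$. But $\theta$ is a random estimate, and we cannot tell when it is far too small. We therefore need a coin whose bias is of order $\lambda$ for \emph{every} $\theta$. We obtain it from Algorithm~\ref{alg:ref}. This sampler uses no estimate of $Z$, and its output density is bounded from above.

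\begin{algorithm}[ht]
Draw $x\sim\cN(0,R^2I)$\;
\RepTimes{$N(t_0)$}{
Draw $z$ and define $\gamma$ as in Algorithm~\ref{alg:mix}, with $t=t_0$ and $c=0$; draw $x^\circ\sim\gamma$\;
Draw points $x'\sim\gamma$, accepting each with probability $\min\{1,e^{V(x^\circ)-V(x')-1}\}$; let $x$ be the first accepted point\;
}
Return $x$ if $x\in K$; otherwise fail\;
\caption{$\Refe$}\label{alg:ref}
\end{algorithm}

The \emph{$b$-coin} calls $\Refe$. It returns tails if the call fails, and otherwise flips the $\varphi(x)$-coin at the returned point $x$. Its bias $b$ depends on $\theta$. The exact sampler is Algorithm~\ref{alg:exact}.

\begin{algorithm}[ht]
Run $\Cool$ and let $\theta$ be its weight\;
Flip the $b$-coin; on tails, restart\;
$y\leftarrow\texttt{Sampling\_attempt}(\theta)$; if it fails or $y\notin K$, restart\;
With probability $1-e^{(t_0|y|^2-1)/2}$, restart\;
Flip a $\frac b{5a(y)}$-coin (Lemma~\ref{lem:divide}); on heads return $y$, and on tails restart\;
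\caption{\texttt{Sample\_exactly}}\label{alg:exact}
\end{algorithm}

We first show that line 5 can be carried out.

\begin{lemma}\label{lem:ref}
For every $\theta>0$ we have $\lambda/4\le b\le1.01\lambda$. In each execution of line 4 of Algorithm~\ref{alg:ref}, the number of tests has second moment $O(1)$, conditionally on $z$ and on all earlier iterations.
\end{lemma}
\begin{proof}
Fix $z$, and use the notation of \eqref{eq:gauss}. Put $\tau=e\,w(x^\circ)$ and $q(\tau)=\E_\gamma\min\{w,\tau\}$. Given $x^\circ$, the accepted point has law
\[
\frac{\min\{w,\tau\}}{q(\tau)}\,\gamma\ \le\ \frac{\E_\gamma w}{q(\tau)}\,\rho_z .
\]
If $x^\circ\in A$, then $\tau\ge w$ on $A$, so $\E_\gamma w/q(\tau)\le1/\rho_z(A)$. In every case $q(\tau)\ge\gamma(A)\min\{e^{-1/4},\tau\}$, so $\E_\gamma w/q(\tau)=O(1+1/w(x^\circ))$. By \eqref{eq:gauss} and Cauchy--Schwarz, the points $x^\circ\notin A$ contribute $O(\sqrt{\gamma(A^c)})$ to the average of this ratio. Hence the accepted point has law at most $(1+\eta')\rho_z$, with $\eta'$ negligible. Given $x^\circ$, the number of tests is geometric with mean $\tau/q(\tau)=O(1+w(x^\circ))$. This proves the second claim.

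Let $\nu'$ be the law of $x$ after the loop, and let $\nu^*$ be its law when ideal steps are used instead. By induction, $\nu'\le(1+\eta')^{N(t_0)}\nu^*$. The factor is $1$ plus a negligible quantity. Both are probability measures, so $\TV(\nu',\nu^*)$ is also negligible.

The starting point has density $f_0\propto e^V$ with respect to $\pi$. By reversibility, $\nu^*$ has density $f=P^{N(t_0)}f_0$. By Lemma~\ref{lem:ideal}(a), $\ln f$ is $L$-Lipschitz with $L=Ge^{-\Lambda}$. Since $\int f\,d\pi=1$, (P2) and Lemma~\ref{lem:radius} give
\[
|\ln f(0)|\le\ln\E_\pi e^{L|x|}\le6\Lambda RL+L^2R^2/2 .
\]
Thus $|f-1|$ is negligible on $K$. By \eqref{eq:mass}, the restriction $\nu$ of $\nu'$ to $K$ satisfies $\nu\le1.01\pi$ and $\nu(K)\ge0.29$. Now $b=\int\varphi\,d\nu$, and \eqref{eq:phi} gives $b\le1.01\lambda$ and
\[
b\ge\frac\lambda{1.01}\Big(\nu(K)-\int(1-p)\,d\nu\Big)\ge\frac\lambda{1.01}(0.29-1.01\cdot0.02)\ge\frac\lambda4 .\qedhere
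\]
\end{proof}

\begin{lemma}\label{lem:divide}
Suppose we have an $\alpha$-coin and a $\beta$-coin with $\alpha>0$ and $\beta\le\alpha/4$. Then we can flip a $(\beta/\alpha)$-coin using $O(1/\alpha)$ flips and other operations in expectation.
\end{lemma}
\begin{proof}
For $j\ge0$, let $s_j=2-2^{-j}$, $H_j=2^{j+4}$ and $p_j=s_j\beta/\alpha\le1/2$. We run a walk on the integers in stages, starting at position $i=1$ in stage $j=0$.

A step in stage $j$ repeats the following round until the walk moves. With probability $s_j/(1+s_j)$, flip the $\beta$-coin and move down on heads. Otherwise, flip the $\alpha$-coin and move up on heads. A step takes at most $3/\alpha$ rounds in expectation, and it goes down with probability $p_j/(1+p_j)\le1/3$. If the walk reaches $0$, return heads. If it reaches $H_j$, continue with stage $j+1$ with probability $(s_j/s_{j+1})^{H_j}$, and otherwise return tails.

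The walk has upward drift at least $1/3$, so stage $j$ takes at most $3H_j$ steps in expectation. We have $(s_j/s_{j+1})^{H_j}\le(1-2^{-j-2})^{H_j}\le e^{-4}$, so stage $j$ is reached with probability at most $e^{-4j}$. The expected total number of steps is therefore $O(1)$.

Give the state $(i,j)$ the value $p_j^i$, and give the outcomes heads and tails the values $1$ and $0$. Both a step and a change of stage preserve the expected value. By optional stopping for this bounded martingale, heads has probability $p_0=\beta/\alpha$.
\end{proof}

Next we convert tests into membership queries. Let $T=n^2R^2\log^8(nR)$.

\begin{lemma}\label{lem:cost}
Each of the following runs can be carried out exactly with $O(T)$ membership queries and $O(nT)$ other operations in expectation: $\Cool$ followed by $\Zin$; $\Refe$ followed by $\Heat$; and $\Zout(y)$ followed by $\Heat$, for any $y\in K$.
\end{lemma}
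\begin{proof}
To perform a test, draw a standard exponential $E$ and succeed if $V(x')-V(x)+\kappa\le E$. We decide this inequality by bisection on $\|x\|_K\in[0,|x|]$ and $\|x'\|_K\in[0,|x'|]$. After $O(\log(n(2+|x|+|x'|)))+2j$ queries, the left side is known to within $2^{-j}$. The density of $E$ is at most $1$, so the test is still undecided with probability at most $2^{1-j}$. Hence it takes $O(\log(n(2+|x|+|x'|)))$ queries in expectation.

By \eqref{eq:levels}, the calls to $\Mix$ in one walk make $\Lambda\sum_{i<\ell}N(t_i)=O(n^2R^2\Lambda^7)$ tests. There are also $O(N(t_0))$ rejection loops. In each of them, the number of tests has second moment $O(1)$, by Observation~\ref{obs:top} and Lemma~\ref{lem:ref}. So the total number $J$ of tests satisfies $(\E J^2)^{1/2}=O(n^2R^2\Lambda^7)$.

Consider all points and all centres $c_i/t_i$ created in the run. Each is a convex combination of earlier ones, the origin and the input $y$, plus possibly a centred Gaussian with covariance at most $R^2I$. So all have norm at most $S$, where $S$ is $R$ plus the sum of the norms of these Gaussians. We have $\E S=(nR\Lambda)^{O(1)}$. By the Cauchy--Schwarz and Jensen inequalities, the expected number of queries is $O(\E[J\log(nS+3)])=O(n^2R^2\Lambda^8)$. Each query, test and Gaussian draw needs $O(n)$ operations.
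\end{proof}

Putting the pieces together gives our main result.

\begin{theorem}\label{thm:main}
Let $K\subset\R^n$ be convex with $\B\subseteq K\subseteq R\B$ and $R\ge2$. Algorithm~\ref{alg:exact} returns a point distributed exactly uniformly on $K$. In expectation, it makes $O(n^2R^2\log^8(nR))$ membership queries and $O(n^3R^2\log^8(nR))$ other operations.
\end{theorem}
\begin{proof}
Call one pass through lines 1--5 an iteration. Iterations are independent and identically distributed. For every $\theta>0$ and $y\in K$, Theorem~\ref{thm:approx} and Lemma~\ref{lem:ref} give
\[
b/5\le0.202\lambda\le a(y)/4 .
\]
So line 5 can be carried out by Lemma~\ref{lem:divide}, with $\alpha=a(y)$ and $\beta=b/5$.

\paragraph{Exact uniformity.}
Condition on $\theta$. We multiply the factors contributed by lines 2--5. The iteration has output density zero outside $K$, and on $K$ its output density with respect to $\pi$ is
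\begin{equation}\label{eq:final}
b\cdot\frac Z\theta\,a(y)\cdot e^{(t_0|y|^2-1)/2}\cdot\frac b{5a(y)}=\frac{Zb^2}{5\theta}\,e^{(t_0|y|^2-1)/2}.
\end{equation}
On $K$ we have $\pi(dy)\propto e^{-t_0|y|^2/2}\,dy$. So for every $\theta$, the output measure is a multiple of Lebesgue measure on $K$. This remains true after averaging over $\theta$. The first successful iteration therefore returns a uniform point.

\paragraph{Running time.}
By Lemma~\ref{lem:weight}, $|\theta/Z-1|\le0.01$ with probability at least $0.995$. In that case $b\ge0.99/4$. Integrating \eqref{eq:final} and using \eqref{eq:mass}, an iteration succeeds with probability at least $0.002$.

By Lemma~\ref{lem:cost}, lines 1--4 make $O(T)$ queries in expectation. Given $\theta$, line 5 is reached with probability at most $b\le1.01\lambda$, because of line 2. When reached, it uses $O(1/a(y))=O(1/\lambda)$ flips in expectation. So it uses $O(1)$ flips per iteration in expectation, whatever $\theta$ is. Each flip costs $O(T)$ queries in expectation, uniformly in $\theta$ and in $y\in K$. Wald's identity, applied to the flips and then to the iterations, gives the bound on queries. The same argument bounds the other operations.
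\end{proof}

\section{Beyond round bodies}\label{sec:general}
We now reduce the dependence on $R$. The correctness of Algorithm~\ref{alg:exact} relies on the inclusions $\B\subseteq K\subseteq R\B$, so we cannot use a rounding procedure that may fail unnoticed. We use deterministic rounding instead \cite[Chapter~4]{GLS}. Given a membership oracle for a convex body $K$ with $\B\subseteq K\subseteq R\B$, the shallow-cut ellipsoid method finds, in time $\mathrm{poly}(n,\log R)$, an invertible affine map $\Phi$ with $\B\subseteq\Phi(K)\subseteq(n+1)\sqrt n\,\B$. Affine maps preserve uniformity, so Theorem~\ref{thm:main} gives the following.

\begin{theorem}\label{thm:round}
Let $K$ be convex with $\B\subseteq K\subseteq R\B$. After deterministic preprocessing in time $\mathrm{poly}(n,\log R)$, independent exactly uniform points of $K$ can be sampled with $\tilde O(n^5)$ expected membership queries each.
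\end{theorem}

A log-concave density may have unbounded support, and truncating it would destroy exactness. We instead dominate it by a heavier-tailed density that is a projective image of a bounded convex body. The link between such densities and convex bodies is classical \cite{Borell}.

\begin{theorem}\label{thm:logconcave}
Let $F:\R^n\to[0,\infty]$ be convex and given by an evaluation oracle. Suppose that $F\le1$ on $\B$ and $F>2$ outside $R\B$. Then the density proportional to $e^{-F}$ can be sampled exactly in expected time $\mathrm{poly}(n,\log R)$.
\end{theorem}
\begin{proof}
Let $m=32n^2$ and $k=m-n-1$. Define
\[
C=\big\{(z,u,v)\in\R^n\times(0,\infty)\times\R^k:\ u+uF(z/u)/m\le1,\ \|v\|_\infty\le u\big\}.
\]
This set is convex, because $uF(z/u)$ is jointly convex. It contains the ball of radius $1/8$ around $(0,\frac12,0)$. Convexity and $F(0)\le1$ give $F(x)\ge|x|/R$ for $|x|>R$. Hence $|z|\le Rm$, $u\le1$ and $|v|\le\sqrt k$ on $C$. One evaluation of $F$ decides membership in $C$. After translating and scaling, Theorem~\ref{thm:round} samples $C$ exactly in the claimed time.

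For a uniform point of $C$, the pair $(x,u)=(z/u,u)$ has density proportional to $u^{m-1}$ on $\{0<u\le(1+F(x)/m)^{-1}\}$. So $x$ has density proportional to $q=(1+F/m)^{-m}$. Since $q\ge e^{-F}$, we may keep $x$ with probability $e^{-F(x)}/q(x)$ and repeat otherwise. The result has the required distribution. It remains to show that $\int q=O(\int e^{-F})$.

Let $s_0=8n$ and $\omega(s)=\vol\{F\le s\}$. As $F(0)\le1$, convexity gives $\omega(s)\le(\frac{s-1}{s_0-1})^n\omega(s_0)$ for $s\ge s_0$. The function $(s-1)^n(1+s/m)^{-m/2}$ is decreasing for $s\ge s_0$, because $2n(m+s)\le m(s-1)$ there. Thus
\begin{align*}
\int_{F>s_0}q&\le\int_{s_0}^\infty\omega(s)\Big(1+\frac sm\Big)^{-m-1}ds\\
&\le\omega(s_0)\Big(1+\frac{s_0}m\Big)^{-m/2}\int_{s_0}^\infty\Big(1+\frac sm\Big)^{-m/2-1}ds
=2\omega(s_0)\Big(1+\frac{s_0}m\Big)^{-m}\le2\int_{F\le s_0}q .
\end{align*}
Where $F\le s_0$, we have $q\le e^{-F+F^2/(2m)}\le e^{1-F}$. Therefore $\int q\le3e\int e^{-F}$.
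\end{proof}

\end{document}
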